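\documentclass[11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\spt}{\operatorname{spt}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

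\begin{document}

\title[Sharp estimates for generic mean curvature flow]{Sharp Curvature and Singular Set Estimates for Generic Mean Curvature Flow in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the mean curvature flow, through all of its singularities, of almost every leaf of a foliation by closed hypersurfaces in $\RR^{n+1}$. We prove that the second fundamental form is bounded in $L^1$ uniformly in time, that it lies in weak $L^3$ in space-time, and that the singular set has finite $(n-1)$-dimensional parabolic Minkowski content. The three estimates are optimal. There is no assumption on dimension, convexity, entropy or multiplicity. The same estimates hold for every smooth closed embedded flow whose linearization grows at most polynomially. The main new ingredient is a quantitative substitute for the multiplicity one conjecture: sheets can come together on a definite proportion of all scales only if a positive Jacobi field grows faster than every power.
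\end{abstract}

\maketitle

\section{Introduction}

A closed embedded hypersurface in $\RR^{n+1}$ moving by mean curvature becomes singular in finite time. One would like to know how large the singular set can be, and how much curvature can concentrate near it. A thin rotational $\mathbb S^{n-1}\times\mathbb S^1$, which collapses onto a sphere, suggests the optimal answer. The second fundamental form $A$ should be bounded in $L^1$ on time slices, it should lie in weak $L^3$ in space-time, and the singular set should have finite $(n-1)$-dimensional measure.

For mean convex flows the theory is well developed. White \cite{Wh00} bounded the dimension of the singular set, and Cheeger--Haslhofer--Naber \cite{CHN13} obtained integral estimates with an arbitrarily small loss. Sharp estimates are due to Colding--Minicozzi \cite{CM16}, Gianniotis--Haslhofer \cite{GH20} and Fang--Li \cite{FL25}. For surfaces in $\RR^3$, Huang and Jiang \cite{HJ25} proved all three estimates without convexity, together with the bounded diameter conjecture. They point out that little is known about non-convex flows when $n>2$.

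The obstacle is multiplicity. The argument of \cite{HJ25} rests on the multiplicity one theorem of Bamler--Kleiner \cite{BK23}. That theorem, like the later proof of Sun--Wang--Xue \cite{SWX26} at the first singular time, depends on the Gauss--Bonnet formula. In higher dimensions the multiplicity one conjecture is open, and is known only under extra hypotheses such as a bound on $\int|A|^n$ \cite{HW26}. The theory of generic flows \cite{CCMS24,CMS23,DHS26} likewise needs, when $n>2$, either low entropy or a restriction on the singularities. For almost every level set of the level set flow, Evans--Spruck \cite{ES95} and Brakke \cite{Bra78} give regularity almost everywhere.

Our first theorem proves the three sharp estimates for generic initial data in every dimension.

\begin{theorem}\label{t:generic}
Let $n\ge2$, let $f:\RR^{n+1}\to\RR$ be smooth, and let $I$ be a compact interval of regular values with $f^{-1}(I)$ compact. For almost every $s\in I$, the level set flow $\cM$ of $f^{-1}(s)$ and its singular set $\cS$ satisfy the following, for some $C=C(f,s)<\infty$.
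\begin{enumerate}
\item For every $t\ge0$,
\[\int_{\cM_t\setminus\cS}|A|\,d\cH^n\le C.\]
\item For every $r>0$,
\[\int_0^\infty\cH^n\big(\{x\in\cM_t\setminus\cS:|A|\ge r^{-1}\}\big)\,dt\le Cr^3.\]
\item For $0<r\le1$, the set $\cS$ is covered by $Cr^{1-n}$ parabolic balls of radius $r$. In particular $\cH^{n-1}_P(\cS)<\infty$.
\item Outside a set of parabolic Hausdorff dimension at most $n-2$, the set $\cS$ is a countable union of bi-Lipschitz images of subsets of $\RR^{n-1}$, and its tangent flows are multiplicity one round cylinders $\RR^{n-1}\times\mathbb S^1$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem applies to almost every nearby parallel hypersurface of any closed embedded hypersurface. It is sharp even for almost every leaf. Indeed, the time slices of the collapsing $\mathbb S^{n-1}\times\mathbb S^1$ form a foliation, and for each leaf $\cH_P^{n-1}(\cS)>0$, $A\notin L^3$, and $\int_{\cM_t}|A|^q$ is unbounded for all $q>1$.
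\end{remark}

Genericity is used only to bound a positive solution of the Jacobi equation
\begin{equation}\label{e:jacobi}
\partial_t\varphi=\Delta\varphi+|A|^2\varphi ,
\end{equation}
and any polynomial bound suffices. This gives our second theorem, which concerns an individual flow.

\begin{theorem}\label{t:smooth}
Let $\{\cM_t\}_{t\in[0,T)}$ be a smooth closed embedded mean curvature flow in $\RR^{n+1}$, $n\ge2$, and let $\varphi$ solve \eqref{e:jacobi} with $\varphi=1$ at $t=0$. Suppose that for some $p<\infty$
\[\int_0^{T-r^2}\!\!\int_{\cM_t}\varphi\;d\cH^n\,dt=O(r^{-p})\qquad\text{as }r\to0.\]
Then (1)--(4) of Theorem \ref{t:generic} hold on $[0,T)$, with $\cS$ the singular set at time $T$.
\end{theorem}

The hypothesis holds for Type I flows by the maximum principle, and for mean convex flows because $\varphi\le CH$. We do not prove that it holds for all flows, and we make no claim about the intrinsic diameter when $n\ge3$.

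The main step is Theorem \ref{t:few}. It says that, uniformly at all points, only $o(\log\frac1r)$ of the dyadic scales above $r$ resemble a higher multiplicity plane, a junction of sheets, or any other model that would spoil the estimates. The logarithm of $\varphi$ gives a Gaussian $L^2$ bound for $A$ of order $\log\frac1r$, which replaces Ilmanen's local Gauss--Bonnet estimate \cite{Il95}. We then introduce a two-point function $\kappa$, comparable to the reciprocal of the distance between sheets. Its logarithm is a subsolution of the heat equation except at \emph{sinks}, where $|A|$ is comparable to $\kappa$. Finally we show that small sinks carry only $o(\log\frac1r)$ of the $L^2$ curvature, for three reasons.
\begin{itemize}
\item A sink that moves is paid for by Huisken's monotonicity formula.
\item A static stable sink is negligible, by Wickramasekera's regularity theory \cite{Wi14}.
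\item A static unstable sink makes $\varphi$ grow exponentially on a region much larger than itself.
\end{itemize}

The function $\kappa$ is a modification of the inscribed curvature studied by Andrews \cite{An12} and Brendle \cite{Bre15}. Treating the separation of sheets as a supersolution away from necks is an idea of Li--Wang \cite{LW22} and Bamler--Kleiner \cite{BK23}. Averaging over level sets comes from \cite{ES95}, and the use of one-sided perturbations to detect instability comes from \cite{CCMS24}. Our covering argument combines the quantitative stratification of \cite{CHN13} with bi-Lipschitz estimates in cylindrical regions, in the manner of \cite{JN21,CM16,FL25,HJ25}.

\section{Preliminary}

\subsection{Notations}
We write $X=(x,t)$ and $d(X,X')=\max\{|x-x'|,|t-t'|^{1/2}\}$. The balls and Hausdorff measures of this metric are $Q_r(X)$ and $\cH^k_P$. Double integrals over a flow are taken with respect to area and time. For an $m$-dimensional flow let
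\[\rho_{X_0}(x,t)=(4\pi(t_0-t))^{-m/2}e^{-|x-x_0|^2/4(t_0-t)},\]
and let $\Theta_{X_0}(r)$ be its integral over the slice $t=t_0-r^2$. This is nondecreasing in $r$ by \cite{Hu90}. All flows have entropy at most $\Lambda$, and hence bounded area ratios.

A \emph{shrinker} is an integral varifold $V$ of entropy at most $\Lambda$ with $\vec H=-x^\perp/2$. If $V\ne0$, its Gaussian area satisfies $F(V)\ge1$. We write $\reg V$ for the set of points near which $V$ is a smooth hypersurface \emph{of multiplicity one}. By Allard's theorem it contains almost every point of density one. A \emph{plane} means a multiplicity one hyperplane. A \emph{cylinder} means a rotation of $\RR^{m-1}\times\mathbb S^1(\sqrt2)$ with multiplicity one. Its Gaussian area is $\lambda_1=\sqrt{2\pi/e}<\pi/2$.

Fix a metric for the weak convergence of Radon measures on $\RR^{m+1}\times(-16,-1)$. A flow is \emph{$\delta$-close to $V$ at $(X,r)$} if, after moving $X$ to the origin and rescaling parabolically by $r^{-1}$, its space-time measure is within $\delta$ of that of $\sqrt{-t}\,V$.

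\subsection{Regularity and uniqueness theorems}

\begin{theorem}[White \cite{Wh05}]\label{t:white}
There is $\epsilon_0\in(0,\frac14)$ with the following property. If $X$ lies on a smooth properly embedded flow and $\Theta_X(r)\le1+2\epsilon_0$, then in $Q_{cr}(X)$ the flow is a single graph with $|\nabla^jA|\le C_jr^{-1-j}$. In particular, when smooth flows converge to a Brakke flow, the convergence is smooth near every point of density one.
\end{theorem}

For a flow starting at time $0$ we define the \emph{density scale}
\[R(X)=\sup\{r\le\sqrt t:\Theta_X(r)\le1+\epsilon_0\},\]
with $R(X)=0$ if there is no such $r$. For smooth flows and their limits, $|A|\le C/R$.

A \emph{classical singularity} of a varifold is a point near which its support consists of three or more $C^{1,\alpha}$ hypersurfaces with boundary, meeting only along their common boundary.

\begin{theorem}[Wickramasekera \cite{Wi14}]\label{t:wick}
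In a smooth Riemannian manifold, consider stationary integral varifolds of codimension one with stable regular part and no classical singularities. The support of such a varifold is smoothly embedded outside a closed set of codimension at least $7$ in the support. Any sequence of them with locally bounded mass subconverges to another one. The convergence is smooth, possibly with multiplicity, away from the singular set of the limit.
\end{theorem}

\begin{theorem}[\cite{CIM15}; \cite{CM15}, {\cite[Theorem 0.5]{CM25}}]\label{t:cm}\leavevmode
\begin{enumerate}
\item A shrinker sufficiently close to a cylinder is a cylinder.
\item For every $\delta>0$ there is $\epsilon(m,\Lambda,\delta)>0$ with the following property. Suppose a smooth flow is $\epsilon$-close to a cylinder at $(X,a)$, and $\Theta_X(b)\ge\lambda_1-\epsilon$ for some $b<a$. Then it is $\delta$-close to the same cylinder at $(X,s)$ for all $s\in[b,a]$.
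\end{enumerate}
\end{theorem}

Part (2) is stated in \cite{CM25} in terms of graphs over a large ball. The two forms are equivalent by Theorem \ref{t:white} and part (1). It passes to limits of smooth flows.

\subsection{Polynomially stable flows}
The two-point curvature of an embedded hypersurface is
\[k(x)=\sup_{y\ne x}\frac{2|\langle y-x,\nu(x)\rangle|}{|y-x|^2}.\]

\begin{definition}\label{d:stable}
Let $\mu$ be an integral Brakke flow in $\RR^{n+1}\times[0,T)$ that is a smooth closed embedded flow on an initial interval $[0,t_1]$. We call $\mu$ \emph{polynomially stable} if there are constants $\Lambda,p$ and smooth properly embedded flows $\cN^i$ in $\RR^{n+2}\times[0,T)$, with solutions $\varphi_i$ of \eqref{e:jacobi}, such that:
\begin{enumerate}
\item $\cN^i\to\mu\times\RR$ as Brakke flows, and $\cN^i$ has entropy at most $\Lambda$;
\item on compact time intervals, each $\cN^i$ has bounded geometry and each $\varphi_i$ has bounded derivatives of all orders $j\ge0$;
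\item $\varphi_i\ge1$ and $|A|\le\Lambda\varphi_i$;
\item $\int_{\cN^i_0}(\log k)_+\,\rho_{(x,0,t)}\le\Lambda$ for all $0<t\le T$ and all $x$ in the convex hull $U$ of $\spt\mu_0$;
\item $\int_0^{T-r^2}\int_{\cN_t^i\cap B_1(U\times\{0\})}\varphi_i\le\Lambda r^{-p}$ for $0<r<1$.
\end{enumerate}
\end{definition}

We show in Section \ref{s:proofs} that the flows in both main theorems are of this kind.

\section{Separation and Jacobi Fields}\label{s:sep}

In Sections \ref{s:sep}--\ref{s:sinks} we put $m=n+1$ and fix one pair $(\cN,\varphi)=(\cN^i,\varphi_i)$. We fix a center as in Definition \ref{d:stable}(4), translate it to $X_0=(0,t_0)$, and integrate over $0\le t<t_0$. Condition (5) is not used in these sections. Unless indicated otherwise, $c$ and $C$ depend only on $m,\Lambda,T$. Set
\[\tau=t_0-t,\quad \rho=\rho_{X_0},\quad w=\log\varphi\ge0,\quad \cE=|A|^2+|\nabla w|^2,\quad \fd=\Big|\vec H+\frac{x^\perp}{2\tau}\Big|^2 .\]
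Huisken's formula gives $\iint\fd\,\rho\le\Lambda$. It also gives $\frac{d}{dt}\int u\rho\le\int\rho\,(\partial_t-\Delta)u$ for bounded Lipschitz $u\ge0$, in the sense of distributions. Since $(\partial_t-\Delta)w=\cE$, the choice $u=(N-w)_+$ yields
\begin{equation}\label{e:fisher}
\iint_{\{w\le N\}}\cE\,\rho\le\Lambda N\qquad\text{for every }N>0 .
\end{equation}

\subsection{The separation function}
Let $\gamma>0$ be a small absolute constant. Choose a smooth function $h$ on $[0,1]$ with $h(s)=s$ for $s\le1-2\gamma$, with $h$ constant for $s\ge1-\gamma$, and with $0\le h'\le1$ and $|h''|\le C/\gamma$. Define
\[\kappa(x,t)=\sup_{y\in\cN_t\setminus\{x\}}\frac{2}{|y-x|}\,h\Big(\frac{|\langle y-x,\nu(x)\rangle|}{|y-x|}\Big),\qquad \Psi=\log\kappa,\qquad G=\min\{|\nabla\Psi|,\kappa\}.\]
Then $k/2\le\kappa\le k$, and all principal curvatures lie in $[-\kappa,\kappa]$. Between nearly parallel sheets, $2/\kappa$ is exactly the distance to the nearest other sheet. This removes the term $|A|^2$ from the evolution inequality there.

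\begin{lemma}\label{l:twopoint}
The function $\kappa$ is locally semiconvex. There are constants $\epsilon_1,c,C_1>0$ such that, as distributions on $\{\kappa>0\}$,
\begin{equation}\label{e:twopoint}
(\partial_t-\Delta)\Psi\le-cG^2+C_1|A|^2\,\mathbf 1_{\{|A|\ge\epsilon_1\kappa\}} .
\end{equation}
\end{lemma}

\begin{proof}
Use polar coordinates for $y$ near $x$. Then $\kappa$ is locally a supremum of functions of $(x,t)$ with uniform $C^2$ bounds, so it is semiconvex. It therefore suffices to prove \eqref{e:twopoint} at points where $\kappa$ is twice differentiable. Where $|A|\ge\epsilon_1\kappa$, it is enough to bound the left side by $C\kappa^2$.

Suppose first that the supremum is attained at $y\neq x$. Write $v=y-x=|v|e$ and $e=s\nu+pu$, where $u$ is a unit tangent vector and $\nu$ is oriented so that $s>0$. Put $\ell=\log h$ and
\[g(v,\nu)=\log|v|-\ell(\langle v,\nu\rangle/|v|).\]
Then $\Psi+g$ has a minimum at $(x,y,t)$. Hence $g_v=|v|^{-1}(e-\ell'(\nu-se))$ is normal to $\cN_t$ at $y$. With $W=\nabla\nu$ we also have
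\[\nabla\Psi=p\,|v|^{-1}(1+s\ell')\,u+p\,\ell'\,Wu .\]
Let $O$ be the rotation of the plane $\operatorname{span}(u,\nu)$ that takes $\nu$ to $g_v/|g_v|$, and put $\xi=Ou-u$. Complete $u$ to an orthonormal frame $e_i$ at $x$. Differentiate twice along the pairs of geodesics with velocities $(e_i,Oe_i)$, and sum. The mean curvature terms cancel against $\partial_tv$, and $(\partial_t-\Delta)\nu=|A|^2\nu$. Thus
\begin{equation}\label{e:second}
(\partial_t-\Delta)\Psi\le s\ell'|A|^2+g_{vv}(\xi,\xi)+2g_{v\nu}(\xi,Wu)-\ell''p^2|Wu|^2 .
\end{equation}

\noindent\textbf{Case 1: $s\le1-2\gamma$.} Here $\ell=\log s$, $\kappa=2s/|v|$ and $\xi=-2pe$. By homogeneity in $v$, we have $g_{vv}(\xi,\xi)=-4p^2/|v|^2$ and $g_{v\nu}(\xi,\cdot)=0$. So the right side of \eqref{e:second} equals
\[|A|^2-(p/s)^2(\kappa^2-|Wu|^2)\le|A|^2 .\]
Moreover $|\nabla\Psi|\le2(p/s)\kappa$ and $p^2\ge\gamma$. If $|A|\le\epsilon_1\kappa$ with $\epsilon_1$ small, the right side is therefore at most $-c|\nabla\Psi|^2$.

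\noindent\textbf{Case 2: $s\ge1-2\gamma$.} Now $p^2\le4\gamma$. Also $\kappa$ is comparable to $|v|^{-1}$, $|\xi|$ is comparable to $p$, and $\xi$ makes an angle $O(p)$ with the line $\RR e$. The first and second derivatives of $s$ with respect to $v$ in the direction $\xi$ are thus $O(p^2|\xi|/|v|)$ and $O(p^2|\xi|^2/|v|^2)$. Since $|\ell''|p^4\le C\gamma$,
\[g_{vv}(\xi,\xi)=-(1+O(\gamma))|\xi|^2/|v|^2\le-cp^2\kappa^2 .\]
The other terms in \eqref{e:second} are $O(\kappa|A|)$, and they vanish unless $p^2\ge\gamma$. As $|\nabla\Psi|\le Cp\kappa$, inequality \eqref{e:twopoint} follows for $\epsilon_1\ll\gamma$.

\noindent\textbf{Case 3: the supremum is attained only as $y\to x$.} For a suitable orientation, $\kappa$ is then the largest eigenvalue of $A$. Let $E$ be its eigenspace and let $u\in E$ be a unit vector. The tensor $\kappa I-A$ is nonnegative, so $\nabla\kappa=\nabla A(u,u)$. Expanding the two-point quotient along the geodesic with velocity $u$, in both directions, gives $\nabla_uA(u,u)=0$. Hence $\nabla\kappa\perp E$.

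Let $e_l$ be the remaining eigenvectors, with eigenvalues $a_l\ge-\kappa$. The second variation of the top eigenvalue, the equation $(\partial_t-\Delta)A=|A|^2A$ and the Codazzi equations give
\[(\partial_t-\Delta)\kappa\le|A|^2\kappa-2\sum_l\frac{(\nabla_uA(u,e_l))^2}{\kappa-a_l}\le|A|^2\kappa-\frac{|\nabla\kappa|^2}{\kappa}.\]
So $(\partial_t-\Delta)\Psi\le|A|^2$. This suffices, since $|A|\ge\kappa$ here.
\end{proof}

\subsection{The separation estimate}
Define the length
\[\theta=\tau\,\big(\tau+|x|^2/4m\big)^{-1/2}.\]
Then $\theta\le\sqrt\tau$ and $|x|/\tau\le C/\theta$. So $\tau,\theta,\rho$ vary by at most a factor $2$ on $Q_{c\theta(X)}(X)$. From $(\partial_t-\Delta)(\tau+|x|^2/4m)=-\frac32$ we get
\begin{equation}\label{e:theta}
(\partial_t-\Delta)\log\theta\le-\frac1{4\tau}.
\end{equation}
For $\Gamma,N\ge1$, the set of \emph{sinks} is
\[\cK=\cK(\Gamma,N)=\{\,|A|\ge\epsilon_1\kappa,\ \ \kappa\theta\ge\Gamma,\ \ w\le N\,\}.\]

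\begin{corollary}\label{c:potential}
If $\Gamma\ge1$ and $e^{N/2}\ge C_1$, then
\begin{equation}\label{e:potential}
\iint_{\{\kappa\theta\ge e^2\Gamma,\ w\le N/2\}}\Big(\frac1\tau+G^2\Big)\rho\ \le\ C+C\iint_{\cK}|A|^2\rho\ \le\ CN .
\end{equation}
\end{corollary}

\begin{proof}
Let $u=\big(\log(\kappa\theta/\Gamma)-C_1e^{-N}\varphi\big)_+$. On $\{w\ge N\}$ we have $(\partial_t-\Delta)(C_1e^{-N}\varphi)\ge C_1|A|^2$. So \eqref{e:twopoint} and \eqref{e:theta} give
\[(\partial_t-\Delta)u\le-\Big(\frac1{4\tau}+cG^2\Big)\mathbf 1_{\{u>0\}}+C_1|A|^2\mathbf 1_{\cK}.\]
At time $0$ we have $\int u\rho\le C$ by Definition \ref{d:stable}(4). Also $u>0$ on the domain of the first integral in \eqref{e:potential}. Huisken's formula gives the first inequality, and \eqref{e:fisher} gives the second.
\end{proof}

We will take $N$ comparable to the number of scales, so the bound $CN$ alone does not limit the proportion of bad scales. The next theorem improves it to $o(N)$. It is proved in Section \ref{s:sinks}.

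\begin{theorem}[Sink estimate]\label{t:sink}
For every $\eta>0$ there are $\Gamma$ and $N_0$, depending only on $m,\Lambda,T,\eta$, such that
\[\iint_{\cK(\Gamma,N)}|A|^2\rho\le\eta N\qquad\text{for all }N\ge N_0 .\]
\end{theorem}

\section{Minimal Limits and Instability}

This section collects five compactness lemmas. The first compares $\kappa$ with the density scale.

\begin{lemma}\label{l:irregular}
There are $c_0,C_0>0$ with the following property. Let $X\in\cN$ and $r=R(X)$. If $t\ge C_0^2r^2$ and $\kappa(X)\,r\le c_0$, then $\iint_{Q_{C_0r}(X)}H^2\ge c_0r^m$.
\end{lemma}

\begin{proof}
Otherwise rescale so that $r=1$, and take counterexamples with $c_0\to0$ and $C_0\to\infty$. Since $\iint H^2\to0$ locally, the slices up to and including the time of $X$ all converge to one stationary integral varifold. Since $\kappa(X)\to0$, it is supported in a hyperplane. By the constancy theorem it is an integer multiple of that hyperplane. This contradicts $\Theta_X(1)=1+\epsilon_0$.
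\end{proof}

\begin{definition}
A smooth hypersurface $\Sigma$ in an open set $\Omega$ has \emph{negligible boundary} if for every $\Omega'\Subset\Omega$ there are Lipschitz functions $\chi_j:\Sigma\cap\Omega'\to[0,1]$ such that each $\chi_j$ vanishes outside a compact subset of $\Sigma$, $\chi_j\to1$ locally uniformly, and $\int|\nabla\chi_j|^2\to0$.
\end{definition}

Suppose that $\Sigma$ is minimal, has locally finite area, and has negligible boundary. Multiplying test fields by $\chi_j$ shows that any union of components of $\Sigma\cap B$ is a stationary varifold in the ball $B$. In particular it satisfies the monotonicity formula. It has no classical singularities, by the trace inequality on a hypersurface with boundary. The same statements hold with the shrinker equation in place of minimality.

\begin{lemma}\label{l:capacity}
Let $V$ be an integral varifold in $\Omega$ with bounded area ratios, which is either stationary or a dilate of a shrinker. Let $\Sigma$ be a union of components of $\reg V$. Let $M_i\to V$ as measures, where the $M_i$ are embedded hypersurfaces converging smoothly near $\reg V$. Suppose there are $E,\kappa_0<\infty$ such that, over every compact subset of $\Sigma$,
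\[\limsup_{i\to\infty}\int_{\{\kappa_i\ge\kappa_0\}}\frac{G_i^2}{1+\Psi_i^2}\le E .\]
Then $\Sigma$ has negligible boundary.
\end{lemma}

\begin{proof}
Fix $\Omega'\Subset\Omega$ and a small $r_0$. For $x\in\Sigma\cap\overline{\Omega'}$, let $r(x)\le r_0$ be the largest radius up to which the mass ratios of $V$ at $x$ stay below Allard's threshold. Then $V$ is a single graph with scale invariant estimates in $B_{cr(x)}(x)$. So each set $\{r\ge a\}$ is relatively compact in $\Sigma$. On compact subsets of $\Sigma$ and for large $i$, the definition of $\kappa_i$ gives
\[\kappa_i\le C/r,\qquad|\nabla\kappa_i|\le C/r^2 .\]

If $r(x)$ is small, there is a point $y\in\spt V\cap B_{Cr(x)}(x)$ at distance at least $cr(x)$ from the tangent plane at $x$. Otherwise, blowing up as in Lemma \ref{l:irregular}, we would get a multiple of a hyperplane with a non-integer mass ratio. Thus $\kappa_i\ge c/r$ where $r$ is small. Consequently $|\nabla\Psi_i|\le CG_i$ where $\kappa_i$ is large.

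Take $1\ll a\ll b$. Let $\chi(\Psi)$ equal $1$ for $\Psi\le a$, equal $0$ for $\Psi\ge b$, and equal $\log(b/\Psi)/\log(b/a)$ in between. Consider $\chi(\Psi_i)$ on $\{r\ge\frac c2e^{-b}\}$, extended by zero. These functions are uniformly Lipschitz, and their Dirichlet energy is at most $CE/\log^2(b/a)+o(1)$. Their limits as $i\to\infty$ are the required cutoffs, as $a\to\infty$ and $b/a\to\infty$.
\end{proof}

\begin{lemma}\label{l:stable}
Let $\Sigma\subset B_1$ be a minimal hypersurface with negligible boundary and area ratios at most $C$. Assume that
\begin{equation}\label{e:almoststable}
\int|A|^2\zeta^2\le\int|\nabla\zeta|^2+\zeta^2\qquad\text{for all }\zeta\in C_c^1(\Sigma).
\end{equation}
\begin{enumerate}
\item $\int_{B_{1/4}\cap\{|A|\ge a\}}|A|^2\to0$ as $a\to\infty$, uniformly in $\Sigma$.
\item There is $c_1>0$ such that, if $\sup_{B_{1/4}}|A|\ge1/c_1$, then $\int_{B_{1/2}\cap\{|A|>c_1\}}|A|\ge c_1$.
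\end{enumerate}
\end{lemma}

\begin{proof}
The product $\Sigma\times\RR$ is minimal for the area weighted by $e^{2z}$, which is the area of a conformal metric. It is stable, by \eqref{e:almoststable} and the inequality $\int(\partial_z\zeta)^2e^{2z}\ge\int\zeta^2e^{2z}$. The cutoffs $\chi_j$ extend stability to the whole smooth part of its closure. So Theorem \ref{t:wick} applies. Any sequence of such $\Sigma$ therefore subconverges smoothly away from a closed set of codimension at least $7$.

By \eqref{e:almoststable}, $\int_{B_s}|A|^2\le Cs^{m-2}$ on small balls. Cover the singular set of the limit in $\overline B_{1/4}$ by finitely many balls with $\sum s_j^{m-2}$ small. This proves (1).

If (2) fails, there is a sequence with $\int_{B_{1/2}}|A|\to0$ and $\sup_{B_{1/4}}|A|\to\infty$. The smooth part of its limit in $B_{1/2}$ is flat. As the singular set has codimension $7$, the limit is a union of disjoint flat disks. The convergence is then smooth on $\overline B_{1/4}$, which is a contradiction.
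\end{proof}

We say that a varifold has a \emph{$c$-patch} at a point $y$ of its support if in $B_{2c}(y)$ it is a single multiplicity one graph of slope at most $1$, on which $|A|\ge c$ and $|A|+|\nabla A|\le1/c$.

\begin{lemma}\label{l:sparse}
Given $c,\beta>0$, the following holds for all large $K$. Let $V$ be a stationary integral varifold in $B_{2K}$ with area ratios at most $C$. Then any $c$-separated set of points in $\overline B_K$ at which $V$ has $c$-patches has at most $\beta K^m$ elements.
\end{lemma}

\begin{proof}
Take a sequence with $K\to\infty$. By Allard's compactness theorem, the varifolds $K^{-1}V$ subconverge to a rectifiable varifold. So for each $\beta'>0$ there is a continuous plane field $\Pi$ with
\[\int_{B_{3K/2}}|T_xV-\Pi(x/K)|\,d\|V\|\le\beta'K^m\]
for large $K$. On each patch the tangent plane oscillates by a definite amount, while $\Pi(\cdot/K)$ is almost constant. So each patch contributes at least some $c'(c)>0$ to this integral. The patches have bounded overlap, and the lemma follows.
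\end{proof}

\begin{lemma}\label{l:growth}
Suppose that flows with positive Jacobi fields $e^{w_i}$ converge smoothly to a static connected minimal hypersurface $\Sigma$, uniformly for $t$ in intervals $I_i$. Regard them as graphs over $\Sigma$, and fix a compact set $D\subset\Sigma$. Let $t'<t''$ lie in $I_i$.
\begin{enumerate}
\item For every Lipschitz function $\zeta$ supported in $D$,
\[\int_\Sigma\zeta^2\big(w_i(t'')-w_i(t')\big)\le\int_{t'}^{t''}\!\!\int_\Sigma3\cE\zeta^2+3|\nabla\zeta|^2+o(1)\zeta^2 .\]
\item Suppose that $-\Delta-|A|^2$ has a Dirichlet eigenvalue less than $-g<0$ on some domain $D'\Subset\Sigma$. Suppose that $t',t''$ are at distance at least $1$ from each other and from the ends of $I_i$. Then, for large $i$,
\[w_i(t'')-w_i(t')\ge g(t''-t')-C(\Sigma,D,D',g)\quad\text{on }D .\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), integrate $(\partial_t-\Delta)w=\cE$ against $\zeta^2$. The change of parametrization contributes errors of size $o(1)|\nabla w|(\zeta^2+|\zeta||\nabla\zeta|)$.

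For (2), first consider positive solutions of \eqref{e:jacobi} on $\Sigma$ itself. The Harnack inequality and comparison with the first Dirichlet eigenfunction of $D'$ give a time $t_*$ such that
\[\min_D\varphi(t+t_*)\ge2e^{gt_*}\max_D\varphi(t).\]
By normalizing and passing to a limit, the same holds without the factor $2$ on the $i$-th flow, for large $i$. Iterate this, and apply the Harnack inequality on the remaining interval.
\end{proof}

\section{The Sink Estimate}\label{s:sinks}

We prove Theorem \ref{t:sink} with $C\eta$ in place of $\eta$, for small $\eta$. The parameters are chosen in the order
\[\eta,\quad c_*,\quad K_1,\quad K,\quad L,\quad\delta,\quad N_0\text{ and }\Gamma .\]
Constants $c,C$ do not depend on them.

\subsection{Levels and boxes}
The \emph{level} of a sink is the dyadic number $\lambda$ with $\lambda\le1/\kappa<2\lambda$. At a sink we have $\lambda\le\theta/\Gamma$ and $\epsilon_1\kappa\le|A|\le\Lambda e^N$. So there are at most $CN$ levels. A sink of level $\lambda$ is \emph{regular} if $R\ge\eta\lambda$.

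\begin{lemma}\label{l:irrsinks}
The sinks that are not regular contribute at most $C\eta^2N$ to $\iint_\cK|A|^2\rho$.
\end{lemma}

\begin{proof}
Fix a level $\lambda$. There $|A|^2\le m\lambda^{-2}$, so the times $t\le(C_0\eta\lambda)^2$ contribute at most $C\eta^2$.

At any other sink $X$ that is not regular, Lemma \ref{l:irregular} applies with $r=R(X)$. Since $|x|/\tau\le C/(\Gamma\lambda)$, it gives $\iint_{Q_{C_0r}(X)}\fd\ge cr^m$ when $\Gamma$ is large. The flow has measure at most $Cr^{m+2}\le C\eta^2\lambda^2r^m$ in $Q_{5C_0r}(X)$. By the Vitali covering lemma, these sinks contribute at most $C\eta^2\iint\fd\,\rho\le C\eta^2$. Now sum over the levels.
\end{proof}

For each level $\lambda$, cover the regular sinks of that level by \emph{boxes}. After translating and rescaling so that $\lambda=1$, a box and its associated sets are
\begin{align*}
\cB&=B_K\times[0,L], & P(\cB)&=B_{4K}\times[2L,3L],\\
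Z(\cB)&=B_{5K}\times[L,4L], & \cB^*&=B_{10K}\times[-1,6L].
\end{align*}
We place the boxes on a lattice, so that the sets $\cB^*$ of one level have overlap bounded in terms of $m$. We keep only the boxes that contain a regular sink of their level. For large $\Gamma$, the functions $\tau,\theta,\rho$ are constant on $\cB^*$ up to a factor $2$. We write $\rho(\cB)$ for one value of $\rho$ there.

In the rescaled coordinates, let $\sigma(\cB)$ be the integral of $|A|^2$ over the regular sinks of level $1$ in $\cB$. Then $\sigma(\cB)\le CK^mL$. It remains to show that
\begin{equation}\label{e:goal}
\sum_\cB\rho(\cB)\,\lambda^m\sigma(\cB)\le C\eta N .
\end{equation}
Each box is assigned the first of the following types that applies. All quantities are computed in the rescaled coordinates of the box.
\begin{itemize}
\item[(I)] $\displaystyle\iint_{\cB^*}|H|>\delta$.
\item[(II)] $\displaystyle\iint_{\cB^*\cap\{w\le3N\}}\frac{\cE+G^2\mathbf 1_{\{\kappa\ge1\}}}{1+\Psi^2}>\eta^{-1}K^mL$.
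\item[(III)] $\sigma(\cB)\le\eta\,\cA(\cB)$, where $\displaystyle\cA(\cB)=K_1^{-1}\iint_{P(\cB)\cap\{w\le3N,\ |A|>c_1/K_1\}}|A|$.
\item[(IV)] All other boxes.
\end{itemize}

\begin{lemma}\label{l:easytypes}
Boxes of types I--III contribute at most $C\eta N+C(K,L,\delta)$ to \eqref{e:goal}.
\end{lemma}

\begin{proof}
We use the original coordinates. For type I there is $\delta'(K,L,\delta)>0$ such that
\[\lambda^m\le\frac2\delta\iint_{\cB^*}\lambda^{-1}|H|\,\mathbf 1_{\{|H|\ge\delta'/\lambda\}} .\]
For large $\Gamma$ we have $H^2\le4\fd$ where this integrand is nonzero. Its sum over dyadic $\lambda$ is at most $2H^2/\delta'$. So type I contributes at most $C(K,L,\delta)\iint\fd\,\rho$.

For type II we use $\sum_\lambda(1+\log^2(\lambda\kappa))^{-1}\le C$. Note that $\lambda\kappa\ge1$ implies $\kappa\theta\ge e^2$ on $\cB^*$. The contribution is therefore at most
\[C\eta\iint_{\{w\le3N\}}\big(\cE+G^2\mathbf 1_{\{\kappa\theta\ge e^2\}}\big)\rho\le C\eta N,\]
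by \eqref{e:fisher} and by \eqref{e:potential} with parameters $(1,6N)$.

For type III, the sum of $(K_1\lambda)^{-1}|A|$ over the levels with $K_1\lambda|A|>c_1$ is at most $2|A|^2/c_1$. Apply \eqref{e:fisher} again.
\end{proof}

\subsection{Static boxes}
By Theorem \ref{t:white} there is $c_*=c_*(\eta)>0$ with the following property. Near a regular sink $X$ of level $1$, the flow in $Q_{4c_*}(X)$ is a single graph of slope at most $\frac12$, with $|A|\ge2c_*$ and $|A|+|\nabla A|\le1/(2c_*)$.

\begin{lemma}\label{l:persist}
Given $K$ and $L$, let $\delta$ be small and $N_0$ large. Let $\cB$ be a box of type IV, and let $X=(x,t_X)$ be a regular sink of its level in $\cB$. Then for every $t\in[t_X,5L]$ the slice $\cN_t$ has a $c_*$-patch at a point within distance $1/L$ of $x$. This patch contains a point of $B_{c_*}(x)$ at which $w\le2N$.
\end{lemma}

\begin{proof}
Let $\delta\to0$ along a sequence. In the limit the measures are nonincreasing in time on $B_{10K}$, and near $X$ the flow is a static minimal graph. At later times the limit measure in $B_{4c_*}(x)$ is bounded by the area measure of this graph. So every point of the support there has density one. By Theorem \ref{t:white} the support is open and closed in the product of the graph with $[t_X,6L)$, and the convergence is smooth. This proves the first claim.

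By the Harnack inequality, $w\le N+C(\eta)$ on the patch at time $t_X-c_*^2$. Let $\Phi\ge0$ be a concave function on $[0,\infty)$ with $|\Phi''|\le1$, such that $\Phi(w)=w$ for $w\le2N$ and $\Phi$ is constant for $w\ge3N$. Let $\zeta$ be a cutoff on the patch, supported in $B_{c_*}(x)$, with $\int\zeta^2=1$ for a fixed area measure. As in Lemma \ref{l:growth}(1),
\[\frac d{dt}\int\zeta^2\Phi(w)\le C(\eta)\Big(1+\int_{\spt\zeta\cap\{w\le3N\}}\cE\Big).\]
On $\spt\zeta$ we have $|\Psi|\le C(\eta)$. Since $\cB$ is not of type II, it follows that $\int\zeta^2\Phi(w)\le N+C(\eta,K,L)$ up to time $5L$. This is less than $2N$ if $N_0$ is large.
\end{proof}

The next proposition is the heart of the proof. A box of type IV contains far more of the energy $\cE$ than its sinks carry, and this remains true after smaller boxes are cut out. Put $g=K_1^{-2}$.

\begin{proposition}\label{p:unstable}
Given $D\ge1$, there is $q=q(m,\Lambda,D)\in(0,\frac1{20})$ such that the parameters can be chosen with the following properties. For every box $\cB$ of type IV, rescaled to level $1$:
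\begin{enumerate}
\item $\sigma(\cB)\le\eta\,gK^mL$;
\item if $\cC$ is a family of type IV boxes $\cB'$ of levels $\lambda'\le q$ with $\sum_\cC(\lambda')^m\le D$, then
\[\iint_{(P(\cB)\setminus\bigcup_\cC Z(\cB'))\cap\{w\le3N\}}\cE\ \ge\ c\,gK^mL .\]
\end{enumerate}
\end{proposition}

\begin{proof}
The constants $K_1$, $K$ and $q$ are fixed below, independently of the sequence that follows. Suppose the proposition fails along a sequence with $L=\ell^2$ and integers $\ell\to\infty$. We let $\delta\to0$ and $N\to\infty$ fast enough for Lemma \ref{l:persist} to hold. We pass to subsequences freely.

\medskip\noindent\textbf{Step 1: a static limit.}
The first variation formula with a cutoff gives
\[\iint_{B_{9K}\times[0,6L]}H^2\le CK^m+C\delta .\]
Divide $[2L,3L]$ into $\ell$ intervals $I$ of length $\ell$. Let $n(I)$ be the sum of $(\lambda')^{m-2}$ over those $\cB'\in\cC$ with $(\lambda')^2L\ge\ell$ for which $Z(\cB')$ meets $\RR^{m+1}\times I$. Each such $Z(\cB')$ meets at most $5(\lambda')^2L/\ell$ of the intervals. So the average of $n(I)$ is at most $5D$.

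Choose $I$ on which each of the following five quantities is at most ten times its average: the number $n(I)$, the integral of $H^2$ over $B_{9K}$, the integral in (II), the integral defining $\cA(\cB)$, and the integral in (2).

On $B_{9K}\times I$, both $\iint|H|$ and $\iint H^2$ tend to zero. Hence the slices converge, uniformly for $t\in I$, to one stationary integral varifold $V$ in $B_{9K}$. After removing two units of time from each end of $I$, the convergence is smooth near $\reg V$.

Let $Y\subset\overline B_K$ be the Hausdorff limit of the spatial positions of the regular sinks of level $1$ in $\cB$. It is nonempty. By Lemma \ref{l:persist}, $V$ has a $c_*$-patch at each point of $Y$. Let $n_Y$ be the cardinality of a maximal $c_*$-separated subset of $Y$. Then, far along the sequence,
\begin{equation}\label{e:sigma}
\sigma(\cB)\le CL\,n_Y .
\end{equation}
By Lemma \ref{l:sparse}, conclusion (1) holds if $K$ is large in terms of $\eta$ and $K_1$. So it is (2) that fails.

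\medskip\noindent\textbf{Step 2: negligible boundary.}
Let $\Sigma$ be the union of the components of $\reg V$ that meet $Y$. By Lemma \ref{l:persist} and the Harnack inequality, on each compact subset of $\Sigma$ we eventually have $w\le3N$ throughout $I$. Since $\cB$ is not of type II, there are times in $I$ at which the spatial integral in (II) is at most $20\eta^{-1}K^m$. By Lemma \ref{l:capacity}, $\Sigma$ has negligible boundary.

\medskip\noindent\textbf{Step 3: instability.}
Cover $Y$ by balls $B_{K_1/8}(z)$ whose centers $z\in Y$ are $K_1/8$-separated. For each $z$, consider the components of $\Sigma\cap B_{K_1}(z)$ that meet $Y\cap B_{K_1/8}(z)$. By monotonicity there are at most $C$ of them.

Suppose that $-\Delta-|A|^2\ge-g$ on all of these components, for every $z$. After scaling by $K_1^{-1}$ they satisfy \eqref{e:almoststable}. Let $n_Z$ be the number of centers. Each patch carries a definite amount of $\int|A|^2$, so Lemma \ref{l:stable}(1) gives
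\[n_Y\le\beta(K_1)\,K_1^{m-2}n_Z ,\]
where $\beta(K_1)\to0$ as $K_1\to\infty$ with $\eta$ fixed. On the other hand, Lemma \ref{l:stable}(2), smooth convergence and the choice of $I$ give
\[\cA(\cB)\ge cL\,K_1^{m-2}n_Z .\]
For $K_1$ large in terms of $\eta$, these bounds and \eqref{e:sigma} imply $\sigma(\cB)\le\eta\cA(\cB)$. This is impossible for a box of type IV.

So some domain in $\Sigma\cap B_{2K}$ has a Dirichlet eigenvalue less than $-g$. Let $\Sigma'$ be the component of $\Sigma\cap B_{4K}$ that contains it. By monotonicity, $\Sigma'\cap B_{3K}$ has area at least $\omega_mK^m$.

\medskip\noindent\textbf{Step 4: cutting out the smaller boxes.}
Multiply one of the cutoffs $\chi_j$ by a radial cutoff. This gives a Lipschitz function $\zeta_0:\Sigma'\to[0,1]$ of compact support with
\[\int\zeta_0^2\ge\tfrac12\omega_mK^m,\qquad\int|\nabla\zeta_0|^2\le CK^{m-2}.\]
Suppose that $Z(\cB')$ meets the part of the flow over $\spt\zeta_0\times I$. By Lemma \ref{l:persist} for $\cB'$, at such a time there is a point with $|A|\ge c_*/\lambda'$ within distance $7K\lambda'$ of that part. The curvature is bounded on a fixed neighborhood of $\spt\zeta_0$. Hence $\lambda'$ is bounded below along the sequence, and so $\cB'$ is eventually counted in $n(I)$.

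For each such $\cB'$, with spatial center $x'$, take a cutoff that vanishes on $B_{6K\lambda'}(x')$ and equals $1$ outside $B_{12K\lambda'}(x')$. Let $\zeta$ be the product of $\zeta_0$ with the minimum of these cutoffs. Since $n(I)\le50D$,
\[\int\zeta^2\ge\big(\tfrac12\omega_m-CDq^2\big)K^m,\qquad\int|\nabla\zeta|^2\le CDK^{m-2}.\]
Fix $q$ so that $CDq^2\le\omega_m/4$. The two parts of Lemma \ref{l:growth} together give
\[\frac3\ell\int_I\!\int\cE\zeta^2\ \ge\ \tfrac14\omega_m\,gK^m-CDK^{m-2}-o(1).\]
The right side is at least $\frac18\omega_mgK^m$ once $K$ is large in terms of $K_1$ and $D$. The integrand is supported in the domain of the integral in (2). By the choice of $I$, conclusion (2) holds with a dimensional constant $c$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sink}]
By Lemmas \ref{l:irrsinks} and \ref{l:easytypes}, only the boxes of type IV remain. Let $D$ be a large dimensional constant, and let $q$ be as in Proposition \ref{p:unstable}. Split the levels into $C$ classes, so that distinct levels in one class differ by a factor of at least $1/q$. We treat one class at a time.

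For a box $\cB$, consider the type IV boxes $\cB'$ of smaller level for which $Z(\cB')$ meets $P(\cB)$. Each of them satisfies $Z(\cB')\subset Z(\cB)$. Call $\cB'$ a \emph{child} of $\cB$ if $Z(\cB')$ is not contained in $Z(\cB'')$ for another such box $\cB''$ of larger level than $\cB'$.

Let $P^\circ(\cB)$ be what remains of $P(\cB)$ after removing the sets $Z(\cB')$ of the children. It avoids $Z(\cB')$ for every smaller box $\cB'$. So the sets $P^\circ(\cB)$ have bounded overlap.

A box $\cB'$ cannot be a child of two boxes $\cB_1,\cB_2$ of levels $\lambda_1<\lambda_2$. Indeed, $Z(\cB_1)$ would contain $Z(\cB')$ and so would meet $P(\cB_2)$. Hence each box has at most $C(m)$ parents.

Let $\mathcal X=\sum\rho(\cB)\lambda^m$, summed over the type IV boxes of the class. It is finite by \eqref{e:fisher}, since each box has a patch on which $w\le2N$ for a definite time. Consider the boxes whose children satisfy $\sum(\lambda'/\lambda)^m>D$. They contribute at most $C(m)D^{-1}\mathcal X\le\mathcal X/2$. Proposition \ref{p:unstable}(2) applies to all the other boxes. Therefore
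\[gK^mL\,\mathcal X\le C\iint_{\{w\le3N\}}\cE\rho\le CN .\]
By Proposition \ref{p:unstable}(1), the boxes of type IV contribute at most $C\eta N$ to \eqref{e:goal}. Finally we increase $N_0$ to absorb the constant $C(K,L,\delta)$.
\end{proof}

\section{Degenerate Scales}

From now on $\mu$ is a polynomially stable flow. Let $\cM$ be the closure of its support in $\RR^{n+1}\times[0,T]$. Put $\cM'=\cM\cap\{t\ge t_1\}$, and fix a dyadic number $r_*\le\min\{1,\sqrt{t_1}/4\}$.

Let $\fS$ be the set of nonzero shrinkers in $\RR^{n+1}$ that are either invariant under $n-1$ independent translations, or stationary cones invariant under $(n-3)_+$ independent translations. Let $\fD\subset\fS$ consist of those that are neither planes nor cylinders. Both sets are compact, by Allard's theorems and Theorem \ref{t:cm}(1).

\begin{theorem}\label{t:few}
For every $\eta>0$ there are $\delta>0$ and $C<\infty$ with the following property. For every $X\in\cM'$ and every $J\ge1$, there are at most $\eta J+C$ dyadic scales $r\in[2^{-J},r_*]$ such that $\mu$ is $\delta$-close to an element of $\fD$ at $(X,r)$.
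\end{theorem}

\begin{proposition}\label{p:limit}
Let $\cN^i$ be smooth embedded flows in $\RR^{m+1}$ with positive Jacobi fields $e^{w_i}$. Assume they converge for $-16<t<-1$ to $\sqrt{-t}\,V$, where $V\neq0$ is a shrinker. Let $N_i\to\infty$. Suppose that on $-4<t<-1$, with center the origin and some fixed $\Gamma'$:
\begin{enumerate}
\item the measure of $\{w_i>N_i/4\}$ tends to zero on compact sets;
\item $\iint_{\{w_i\le N_i/2\}}\cE\rho$ is bounded;
\item $\iint_{\{\kappa\theta\ge\Gamma',\ w_i\le N_i/2\}}(\tau^{-1}+G^2)\rho\le1$.
\end{enumerate}
If $V$ is invariant under $m-1$ translations, or is a stationary cone invariant under $m-3$ translations, then $V$ is a plane or a cylinder.
\end{proposition}

\begin{proof}
The convergence is smooth along $\Sigma=\reg V$. By (1) and the Harnack inequality, $w_i\le N_i/2$ on compact parts of the flow of $\Sigma$ for large $i$. By (3) and Lemma \ref{l:capacity}, $\Sigma$ has negligible boundary. So $\Sigma$ is a shrinker, and hence so is $V'=V-\Sigma$.

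We claim that $V'=0$. Suppose not. For fixed $r>0$, the sets $\{R\ge r\}$ accumulate only on the flow of $\Sigma$. Since $F(V')\log4>1$, there are a ball $B$ and $\beta>0$, independent of $r$, with
\[\liminf_{i\to\infty}\iint_{\{R<r,\ x\in B\}}\tau^{-1}\rho\ge1+\beta .\]
The integrals $\iint H^2$ are locally bounded. So by Lemma \ref{l:irregular} and the Vitali covering lemma, the part of this set where $\kappa\theta<\Gamma'$ has measure $O(r^2)$. For small $r$ this contradicts (1) and (3). Thus $V=\Sigma$.

Suppose $V$ is invariant under $m-1$ translations. Each component of $\Sigma$ is the product of $\RR^{m-1}$ with an embedded arc, and is itself a shrinker. So the closure of the arc is a smooth embedded shrinking curve without endpoints. By \cite{AL86} it is a line through the origin or the circle. Two such curves would cut each other into arcs with endpoints. So $V$ is a plane or a cylinder.

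Suppose instead that $V$ is a stationary cone invariant under $m-3$ translations. If $\Sigma$ is stable, Theorem \ref{t:wick} shows that $V$ has no singular points, so it is a plane.

Otherwise some domain $D'\Subset\Sigma$ has a Dirichlet eigenvalue less than $-g<0$. Apply Lemma \ref{l:growth}(2), rescaled, to $\epsilon D'$. Between the times $-3$ and $-2$, the function $w_i$ grows there by at least $g\epsilon^{-2}-C$. A Harnack chain along the cone joins $\epsilon D'$ to $D'$ in bounded time with $O(\log\frac1\epsilon)$ steps. Hence, for large $i$,
\[w_i(-\tfrac32)-w_i(-\tfrac72)\ge g\epsilon^{-2}-C\log\tfrac1\epsilon\quad\text{on }D'.\]
For small $\epsilon$ this contradicts (2) and Lemma \ref{l:growth}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:few}]
We may assume that $J$ is large. Use the flows $\cN^i$ of Definition \ref{d:stable}, with center $(x,0,t)$, and put $N=C_*J$. By Definition \ref{d:stable}(5) we can fix $C_*$ so that the set
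\[\{w>N/4,\ \tau\ge4^{-J}\}\]
has measure at most $\Lambda2^{-(m+3)J}$ within unit spatial distance of the center.

By Theorem \ref{t:sink} we can choose $\Gamma$ so that the left side of \eqref{e:potential} is at most $\eta J/2$. Call $j\le J$ \emph{good} if, on the time interval $4^{-j}<\tau<4^{-j+1}$, that integral is at most $1$ and
\[\iint_{\{w\le N/2\}}\cE\rho\le C_*\Lambda/\eta .\]
By \eqref{e:fisher}, at most $\eta J$ indices are not good. For fixed $X$ and $J$, pass to a subsequence in $i$ along which the set of good indices is constant.

We claim that there are $\delta$ and $j_0$, independent of $X$ and $J$, such that $\mu$ is not $\delta$-close to $\fD$ at $(X,2^{-j})$ for any good $j\ge j_0$. Otherwise a diagonal sequence of rescalings of the $\cN^i$ converges to the flow of $V\times\RR$ for some $V\in\fD$. This sequence satisfies the hypotheses of Proposition \ref{p:limit}. So $V$ is a plane or a cylinder, which is a contradiction.
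\end{proof}

Below the density of the cylinder there are no degenerate models at all.

\begin{lemma}\label{l:low}
If the flow of $V\in\fS$ is a limit of rescalings of $\mu$ and $F(V)<\lambda_1$, then $V$ is a plane.
\end{lemma}

\begin{proof}
All densities of $V$ are less than $\pi/2$. So an iterated tangent cone of $V$ made of half-hyperplanes is either a plane or a multiplicity one triple junction. The latter is impossible. Its product with $\RR$ would be a limit of smooth properly embedded flows, and by Theorem \ref{t:white} a loop around the junction would cross such a hypersurface transversally exactly three times.

If $V$ has $n-1$ translation symmetries, its cross section is therefore a smooth embedded shrinking curve. By \cite{AL86} and $F(V)<\lambda_1$, it is a line.

Now let $V$ be a stationary cone. A two-dimensional cross section without junctions is the cone over a great circle. By dimension reduction, a three-dimensional cross section is then the cone over a smooth closed embedded minimal surface in $\mathbb S^3$ of area less than $2\pi^2$. By Marques--Neves \cite[Theorem B]{MN14}, such a surface is a great sphere.
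\end{proof}

\section{Cylindrical Regions and Covering Theorems}

We write $\#_r(E)$ for the least number of parabolic balls of radius $r$ that cover $E$. The radii $r,s$ in this section are dyadic. The first lemma is the counting argument of \cite{CHN13}, with a few exceptional scales allowed.

\begin{lemma}\label{l:count}
For every $\alpha>0$ there is $\eta>0$ with the following property. Let $r\le s\le r_*$ and $E\subset\cM'\cap Q_s(Y)$. Suppose that at each $X\in E$ there are at most $\eta\log_2(s/r)+C_0$ dyadic scales in $[r,s]$ at which $\mu$ is $\delta$-close to $\fS$. Then
\[\#_r(E)\le C(n,\Lambda,\alpha,\delta,C_0)\,(s/r)^{n-2+\alpha}.\]
\end{lemma}

\begin{proof}
Let $\gamma=2^{-a}$ and $s_j=\gamma^js$, and let $J$ be the first index with $s_J\le r$. Call $j$ \emph{good} for $X$ if $\mu$ is not $\delta$-close to $\fS$ at $(X,s_j)$, if $s_j/\beta\le r_*$, and if $\Theta_X(s_j/\beta)-\Theta_X(\beta s_j)\le\beta$.

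We claim that, for small $\beta$, the points of a ball of radius $s_j$ for which $j$ is good are covered by $C_n\gamma^{2-n}$ balls of radius $s_{j+1}$. To see this, rescale and let $\beta\to0$. The limit flow is backward self-similar about each limit point, and the corresponding shrinker $V$ is not in $\fS$. Composing dilations about two such points shows that $V$ is invariant along their spatial difference. It also shows that $V$ is a stationary cone if their times differ \cite{Wh97}. So the limit points lie either in an $(n-2)$-plane at one time, or in the product of an $(n-4)$-plane with the time axis. This proves the claim.

Each point has at most $\eta aJ+C$ bad indices. At those we use the trivial bound $C_n\gamma^{-n-3}$. Sorting the points by their sets of bad indices gives
\[\#_r(E)\le(2C_n\gamma^{2-n})^J\,\gamma^{-5(\eta aJ+C)} .\]
Choose $\gamma$ with $2C_n\le\gamma^{-\alpha/2}$, and then $\eta\le\alpha/(10a)$.
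\end{proof}

\begin{lemma}\label{l:lip}
There are $\delta_0>0$ and $C_2<\infty$ with the following property. Suppose $\mu$ is $\delta_0$-close at $(X,s)$, for all $s\in(b,a]$, to one cylinder. Let $\pi$ be the orthogonal projection onto its axis. If $X'\in\cM$ satisfies $t'\ge t$ and $C_2b<d(X,X')\le a$, then
\[|\pi(x-x')|\ge\tfrac12d(X,X').\]
\end{lemma}

\begin{proof}
Rescale so that $d(X,X')=1$, and let $\delta_0\to0$ and $C_2\to\infty$. The limit flow is the shrinking cylinder up to its extinction at the time of $X$. The limit of $X'$ has Gaussian density at least one and is not earlier than $X$. So it lies on the axis at the extinction time.
\end{proof}

Decrease $\delta_0$ so that Theorem \ref{t:cm}(1) applies to $2\delta_0$-close shrinkers. Let $\epsilon<\frac14$ be given by Theorem \ref{t:cm}(2) for $\delta_0/2$. Choose $\epsilon'\le\epsilon$ so that $\epsilon'$-closeness to a cylinder at $(X,a)$ implies $\Theta_X(2a)\ge\lambda_1-\epsilon$.

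For $X\in\cM'$, let $a(X)$ be the largest dyadic $s\le r_*$ such that $\mu$ is $\epsilon'$-close to a cylinder at $(X,s)$. Put $a(X)=0$ if there is none. If $a(X)>0$, let
\[b(X)=\inf\{s>0:\Theta_X(s)\ge\lambda_1-\epsilon\}.\]
Then $R(X)\le b(X)\le2a(X)$. Between the scales $b(X)$ and $a(X)$ the flow stays close to one cylinder. Above and below this range we gain almost a full dimension.

\begin{proposition}\label{p:slack}
For every $\alpha>0$ there is $C$ such that, for $r\le s\le r_*$ and all $Y$,
\begin{align}
\#_r\{X\in\cM':R(X)\le r,\ a(X)\le r\}&\le Cr^{2-n-\alpha},\label{e:before}\\
\#_r\{X\in\cM'\cap Q_s(Y):R(X)\le r,\ \Theta_X(s)\le\lambda_1-\epsilon\}&\le C(s/r)^{n-2+\alpha}.\label{e:after}
\end{align}
\end{proposition}

\begin{proof}
In both cases $\Theta_X\ge1+\epsilon_0$ at scales above $r$. So at those scales the flow is not close to a plane. In \eqref{e:before} it is not close to a cylinder either, and Theorem \ref{t:few} verifies the hypothesis of Lemma \ref{l:count}. In \eqref{e:after}, Lemma \ref{l:low} and compactness give $\delta>0$ such that the flow is not $\delta$-close to $\fS$ at any scale in $[r,s/4]$. So Lemma \ref{l:count} applies again.
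\end{proof}

Apply \eqref{e:before} with $\alpha=\frac12$, and take a finite net of axes. For each dyadic $a$, this divides $\{X:a(X)=a\}$ into at most $Ca^{3/2-n}$ sets $\cG$, which we call \emph{cylindrical regions}. Each $\cG$ has diameter at most $a_\cG=a$, and Lemma \ref{l:lip} applies at all of its points with one projection $\pi$. Summing over $a$,
\begin{equation}\label{e:content}
\sum_\cG a_\cG^{\,n-1}\le C .
\end{equation}

\begin{theorem}[Space-time covering]\label{t:spacetime}
For all $r\le r_*$,
\[\#_r\{X\in\cM':R(X)\le r\}\le Cr^{1-n}.\]
\end{theorem}

\begin{proof}
Points with $a(X)\le r$ are handled by \eqref{e:before}. Fix a region $\cG$ with $a=a_\cG>r$. By Lemma \ref{l:lip}, a $4C_2s$-separated subset of $\cG\cap\{b\le2s\}$ projects to an $s$-separated subset of an $(n-1)$-dimensional ball of radius $a$. Hence
\[\#_s(\cG\cap\{b\le2s\})\le C(a/s)^{n-1}\qquad\text{for }s\le a .\]
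We use this with $s=r$ for the points with $b\le2r$. For the points with $s<b\le2s$ and $s>r$, we combine it with \eqref{e:after}. This gives
\[\#_r(\cG\cap\{R\le r\})\le C\sum_{r\le s\le a}(a/s)^{n-1}(s/r)^{n-3/2}\le C(a/r)^{n-1}.\]
Now sum over $\cG$ using \eqref{e:content}.
\end{proof}

\begin{theorem}[Time-slice covering]\label{t:slice}
There is $C$ such that, for all $t\in[t_1,T)$,
\[\sum_{r\le r_*}r^{n-1}\,\#_r\{X\in\cM_t:r/2<R(X)\le r\}\le C .\]
\end{theorem}

\begin{proof}
Points with $a(X)\le r$ contribute a convergent sum, by \eqref{e:before}. Fix a region $\cG$. For each $s\le a_\cG$, let $E_s$ be a maximal $s$-separated subset of $\cG\cap\cM_t\cap\{s<b\le2s\}$. Recall that $R\le b$. By \eqref{e:after}, the region $\cG$ contributes at most $C\sum_ss^{n-1}|E_s|$. In view of \eqref{e:content}, it suffices to show that for small $c$ the balls $B_{cs}(\pi x)$ in the axis, with $X\in E_s$ and $s$ arbitrary, have bounded overlap.

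Suppose that the balls of $X\in E_s$ and $X'\in E_{s'}$ meet, where $s'\le s$. Lemma \ref{l:lip} at $X'$ gives
\[d(X,X')\le\max\{2C_2s',4cs\}.\]
So the overlap is bounded provided that $s'>cs$.

Suppose instead that $s'\le cs$. For small $c$ we must have $\Theta_{X'}(s/2)\ge\lambda_1-\epsilon/2$. Otherwise $\Theta_{X'}$ stays in $[\lambda_1-\epsilon,\lambda_1-\epsilon/2]$ on an arbitrarily long range of scales, on which the flow is $\delta_0$-close to a cylinder. A limit would be a shrinker close to a cylinder with a different Gaussian area, contrary to Theorem \ref{t:cm}(1).

Since $d(X,X')\le Ccs$, it follows that $\Theta_X(s)>\lambda_1-\epsilon$ for small $c$. This contradicts $b(X)>s$.
\end{proof}

\section{Proof of Main Theorems}\label{s:proofs}

\begin{proposition}\label{p:final}
Every polynomially stable flow satisfies (1)--(4) of Theorem \ref{t:generic}.
\end{proposition}

\begin{proof}
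The flow is smooth on $[0,t_1]$, so we need only consider $\cM'$. There $|A|\le C/R$ and $\cS\subset\{R=0\}$. A ball of radius $r$ carries area at most $Cr^n$ on each slice, and space-time measure at most $Cr^{n+2}$. So (1) follows from Theorem \ref{t:slice}, while (2) and (3) follow from Theorem \ref{t:spacetime}.

For (4), the singular points with $a(X)=0$ form a set of dimension at most $n-2$, by \eqref{e:before} with $\alpha$ arbitrary. The same holds for those with $b(X)>0$, by \eqref{e:after}. The remaining points lie in the countably many sets $\cG\cap\{b=0\}$. On each of these, $\pi$ is bi-Lipschitz by Lemma \ref{l:lip}, and all tangent flows are cylinders by Theorem \ref{t:cm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
Take $\cN^i=\cM\times\RR$ and $\varphi_i=\varphi$. The maximum principle gives $\varphi\ge1$ and $|A|\le C\varphi$. So the flow is polynomially stable, and Proposition \ref{p:final} applies.
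\end{proof}

\begin{proof}[Proof of Theorem \ref{t:generic}]
Fix an open interval $I'$ with closure in the interior of $I$. Let $u_0=\beta\circ f$, where $\beta$ is smooth and nondecreasing, is the identity on $I'$, and has derivative supported in the interior of $I$. Let $u$ be the solution of the level set equation with initial data $u_0$. For $s\in I'$, the level set flow of $f^{-1}(s)$ is $\{u=s\}$. Fix $T$ larger than all of the extinction times.

By \cite{ES91}, $u$ is the locally uniform limit of smooth functions $u^\varepsilon$ with initial data $u_0$ and $|\nabla u^\varepsilon|\le\sup|\nabla u_0|$, such that the graphs
\[\cN^{\varepsilon,s}_t=\{(x,z):u^\varepsilon(x,t)-\varepsilon z=s\}\]
move by mean curvature. For fixed $\varepsilon$ they have bounded geometry. Let $C_3=1+\sup|\nabla u_0|$ and
\[\varphi=C_3\big(\varepsilon^2+|\nabla u^\varepsilon|^2\big)^{-1/2}.\]
This is a multiple of the vertical component $\nu_z$ of the normal, so it solves \eqref{e:jacobi}. Also $1\le\varphi\le C_3/\varepsilon$.

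By the coarea formula the initial graphs have uniformly bounded area ratios, and hence bounded entropy. Taylor's formula for $u_0-\varepsilon z$ gives $k\le C\varphi$ at $t=0$. So $|A|\le C\varphi$ at all times, by the maximum principle. At $t=0$ we have $\varphi\le C$ on $\{|z|\le c(s)/\varepsilon\}$, and the rest of the graph has Gaussian weight $O(e^{-c/\varepsilon^2})$. This proves (2)--(4) of Definition \ref{d:stable}.

The coarea formula also gives
\[\int_{I'}\int_0^T\!\!\int_{\cN^{\varepsilon,s}_t}\varphi\,e^{-|x|-|z|}\,d\cH^{n+1}dt\,ds\le C_3T\int_{\RR^{n+2}}e^{-|x|-|z|}.\]
By Fatou's lemma, for almost every $s$ there is a sequence $\varepsilon_i\to0$ along which the inner double integral is bounded. This is condition (5), with $p=0$.

A subsequence of the $\cN^{\varepsilon_i,s}$ converges to an integral Brakke flow \cite{Il94}. Since $|\nu_z|=\varepsilon_i\varphi/C_3\to0$ in $L^1_{\rm loc}$, the limit has the form $\mu\times\RR$.

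The support of $\mu$ lies in $\{u=s\}$. Conversely, a continuous function has only countably many local extreme values, so we may assume that $s$ is not one of them. Then the flows $\cN^{\varepsilon_i,s}$ pass arbitrarily close to every point of $\{u=s,\ t>0\}\times\{0\}$. By the monotonicity formula, all of these points lie in the support of $\mu$. The initial graphs converge smoothly to $f^{-1}(s)\times\RR$, so $\mu$ is the smooth multiplicity one flow for a short time.

Thus $\mu$ is polynomially stable, and its support is the level set flow. Proposition \ref{p:final} completes the proof.
\end{proof}

\begin{thebibliography}{CCMS24}

\bibitem[AL86]{AL86} U. Abresch and J. Langer, \emph{The normalized curve shortening flow and homothetic solutions}, J. Differential Geom. 23 (1986).

\bibitem[An12]{An12} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

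\bibitem[BK23]{BK23} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem[Bra78]{Bra78} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton Univ. Press, 1978.

\bibitem[Bre15]{Bre15} S. Brendle, \emph{A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. 202 (2015).

\bibitem[CHN13]{CHN13} J. Cheeger, R. Haslhofer and A. Naber, \emph{Quantitative stratification and the regularity of mean curvature flow}, Geom. Funct. Anal. 23 (2013).

\bibitem[CCMS24]{CCMS24} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. 237 (2024).

\bibitem[CMS23]{CMS23} O. Chodosh, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic low-entropy initial data II}, arXiv:2309.03856.

\bibitem[CIM15]{CIM15} T. Colding, T. Ilmanen and W. Minicozzi, \emph{Rigidity of generic singularities of mean curvature flow}, Publ. Math. IH\'ES 121 (2015).

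\bibitem[CM15]{CM15} T. Colding and W. Minicozzi, \emph{Uniqueness of blowups and \L ojasiewicz inequalities}, Ann. of Math. 182 (2015).

\bibitem[CM16]{CM16} T. Colding and W. Minicozzi, \emph{The singular set of mean curvature flow with generic singularities}, Invent. Math. 204 (2016).

\bibitem[CM25]{CM25} T. Colding and W. Minicozzi, \emph{Quantitative uniqueness for mean curvature flow}, arXiv:2502.03634.

\bibitem[DHS26]{DHS26} J. M. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

\bibitem[ES91]{ES91} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991).

\bibitem[ES95]{ES95} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature IV}, J. Geom. Anal. 5 (1995).

\bibitem[FL25]{FL25} H. Fang and Y. Li, \emph{Volume estimates for the singular sets of mean curvature flows}, arXiv:2504.09811.

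\bibitem[GH20]{GH20} P. Gianniotis and R. Haslhofer, \emph{Diameter and curvature control under mean curvature flow}, Amer. J. Math. 142 (2020).

\bibitem[HW26]{HW26} Y. Han and Z. Wang, \emph{Singularities of mean curvature flow with bounded total curvature II: multiplicity one}, arXiv:2611.29956.

\bibitem[HJ25]{HJ25} Y. Huang and W. Jiang, \emph{The bounded diameter conjecture and sharp geometric estimates for mean curvature flow}, arXiv preprint, October 2025.

\bibitem[Hu90]{Hu90} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem[Il94]{Il94} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).

\bibitem[Il95]{Il95} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, 1995, arXiv:2601.21133.

\bibitem[JN21]{JN21} W. Jiang and A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).

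\bibitem[LW22]{LW22} H. Li and B. Wang, \emph{On Ilmanen's multiplicity-one conjecture for mean curvature flow with type-I mean curvature}, J. Eur. Math. Soc. 24 (2022).

\bibitem[MN14]{MN14} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. 179 (2014).

\bibitem[SWX26]{SWX26} A. Sun, Z. Wang and J. Xue, \emph{Multiplicity one for mean curvature flow of surfaces at the first singular time}, arXiv:2612.16874.

\bibitem[Wh97]{Wh97} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).

\bibitem[Wh00]{Wh00} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).

\bibitem[Wh05]{Wh05} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

\bibitem[Wi14]{Wi14} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014).

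\end{thebibliography}

\end{document}
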